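# Bernoulli convolutions with rational parameter are absolutely continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bernoulli convolution $\nu_\lambda$ has a density in $L^2$ for every rational $\lambda\in(1/2,1)$. More generally, a homogeneous self-similar measure on the line with algebraic parameters is absolutely continuous whenever its entropy exceeds its Lyapunov exponent. This threshold is sharp. The proof rests on a structure theorem for the frequencies at which the Fourier transform is large. As an application, the survival probability in reactive gambling, which is singular when bets are doubled and halved, can be absolutely continuous for other multipliers.

## 1. Introduction

Fix $\lambda\in(0,1)$ and put $\theta=1/\lambda$ and $\chi=\log\theta$. Let $A,A_0,A_1,\dots$ be i.i.d. discrete real random variables with finite Shannon entropy $H(A)$, such that $\sum_j|A_j|\lambda^j<\infty$ almost surely. Define

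$$\nu=\text{law of }\sum_{j\ge0}A_j\lambda^j,\qquad h=h(A,\lambda)=\lim_{n\to\infty}\frac1nH\Big(\sum_{j<n}A_j\lambda^j\Big).$$

When $A$ takes finitely many values, $\nu$ is a homogeneous self-similar measure. When $A$ is uniform on $\{\pm1\}$, it is the Bernoulli convolution $\nu_\lambda$. There are *no exact overlaps* if distinct digit strings of equal length give distinct sums. In that case $h=H(A)$.

If $h<\chi$, then $\nu$ is singular. Indeed, by the law of large numbers for long blocks of digits, most of its mass lies in $e^{n\chi'}$ intervals of length $O(\lambda^n)$, for some $\chi'<\chi$. The problem is the converse.

### Previous results

Erdős [Er] proved that $\nu_\lambda$ is singular when $\theta\in(1,2)$ is a Pisot number. The same is now known for quartic Salem numbers [OA, CFMZ]. Solomyak [So] proved absolute continuity for almost every $\lambda\in(1/2,1)$, and Shmerkin [Sh1] showed that the exceptions form a set of dimension zero. These two theorems do not decide any specified parameter. Hochman [Ho] proved that $\dim\nu=\min(1,h/\chi)$ for algebraic parameters.

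Explicit absolutely continuous examples are due to Garsia [Ga], Varjú [Va], Kittle [Ki], and Kittle and Kogler [KK1, KK4]. They require either Mahler measure equal or close to $2$, or $\lambda$ close to $1$ in terms of its arithmetic complexity. For rational $\lambda=1-p/q$, the known sufficient conditions are:

- $p/q\le c(\log\log q)^{-2}$, with a very small constant $c$ [KK1];
- $p/q\le(2+\log q)^{-3}$, which covers $1-1/n$ for $n\ge588$ [KK4].

Parameters such as $2/3$, $3/4$ and $9/10$ remained undecided. Kittle and Kogler [KK1] state the folklore conjecture that $h>\chi$ implies absolute continuity, and note that it was not known for any class of self-similar measures.

### New results

Call $\theta$ a *PS number* if it is an algebraic integer whose other conjugates all have modulus at most $1$, that is, a Pisot or Salem number.

**Theorem 1.** *Let $\lambda\in(0,1)$ be algebraic. Assume that the values of $A$ are algebraic, or that $\theta$ is not a PS number.*

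*(a) If $h>\chi$, then $\nu$ is absolutely continuous, with a density in $L^q$ for some $q>1$.*

*(b) Suppose that $A$ takes finitely many algebraic values with probabilities $p_i$, that there are no exact overlaps, and that $\sum p_i^2<\lambda$. Then $\nu$ has a density in $L^2$.*

**Corollary 2.** *Let $\lambda\in(1/2,1)$ be rational, or more generally algebraic and not a root of a nonzero polynomial with coefficients in $\{0,\pm1\}$. Then $\nu_\lambda$ has a density in $L^2$. If $\lambda>1/\sqrt2$, the density is continuous.*

The first assertion is Theorem 1(b). For the second, $\nu_\lambda$ is the convolution of two scaled copies of $\nu_{\lambda^2}$, and both lie in $L^2$.

The hypothesis on the digits in Theorem 1 cannot be dropped. Projections of the natural measure on the Sierpiński carpet have $h=\log8>\log3=\chi$ for every irrational slope, yet they are singular for a residual set of slopes [SV]. By Theorem 1(b), they are in $L^2$ for every algebraic irrational slope.

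Our starting point was the gambling model of Guha Roy, Peres, Qin and Zuo [GPQZ]. A gambler wins each round with probability $p\in(0,1/2)$. The target bet is multiplied by $\theta$ after a win and divided by $\theta$ after a loss. For $\theta=2$, they prove that the survival probability is a singular function of the initial fortune, for every such $p$. Section 7 gives an entropy criterion for every algebraic $\theta$, with the following consequence.

**Corollary 3.** *For $\theta=3/2$, the survival probability is a singular function of the initial fortune when $0<p\le1/11$. It is absolutely continuous when $1/8\le p<1/2$.*

We do not treat the critical case $h=\chi$, transcendental $\lambda$, or general unequal contraction ratios.

### Method

Shmerkin [Sh1] observed that a measure of dimension one becomes absolutely continuous when convolved with a measure having power Fourier decay. Power decay is not known for $\nu_{2/3}$, and we do not prove it. We show instead that the frequencies where the Fourier transform exceeds $e^{-k}$ split into $e^{o(k)}$ sets, each of which branches at only $O(k)$ scales (Theorem 4). This is enough for the convolution argument.

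The Subspace Theorem controls the number of sets (Section 3). An entropy argument at a second place of a number field controls the number of scales (Section 4).

### Results used

**(T1) Dimension.** If $A$ takes finitely many values and $h>\chi$, then $\nu([x-s,x+s])=s^{1+o(1)}$ as $s\to0$, for $\nu$-almost every $x$. For algebraic parameters this follows from [Ho, FH]; see also [KK2, Theorem 1.1]. The general case is [KK3, Theorem 1.1], which we need only for transcendental digits.

**(T2) Correlation dimension** [Sh2]. Under the hypotheses of Theorem 1(b), $(\nu\times\nu)\{|x-y|\le s\}\le s^{1-o(1)}$ as $s\to0$.

**(T3) Sums of $S$-integers** [Ev, Theorem 2]. Let $E$ be a number field and $S$ a finite set of places containing the archimedean ones. Normalize the absolute values so that the product formula and the triangle inequality hold. Given $w\in S$, $N\ge1$ and $\varepsilon>0$, there is $c>0$ such that

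$$|x_1+\dots+x_N|_w\prod_{s=1}^N\prod_{v\in S}|x_s|_v\ \ge\ c\,\max_s|x_s|_w\Big(\prod_{v\in S}\max(1,|x_1|_v,\dots,|x_N|_v)\Big)^{-\varepsilon}$$

for all $S$-integers $x_1,\dots,x_N$ with no vanishing nonempty subsum. This is a consequence of the Subspace Theorem.

**(T4) Kolmogorov–Rogozin inequality** [Ro]. Suppose that each of $m$ independent real random variables lies in any closed interval of length $s$ with probability at most $1/2$. Then their sum lies in any such interval with probability at most $C/\sqrt m$, where $C$ is absolute.

## 2. Frequencies of low energy

From now on $\lambda$ is algebraic, $K=\mathbb Q(\lambda)$ and $r=[K:\mathbb Q]$. A set $\mathcal B$ is *admissible* in either of two cases:

- **Case I:** $\mathcal B=\{1\}$ and $\theta$ is not a PS number.
- **Case II:** $\mathcal B=\{1,\tau\}$, where $\tau$ is a real algebraic number outside $K$.

Fix an admissible $\mathcal B$. The letter $C$ denotes constants depending only on $\lambda$ and $\mathcal B$. Write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and set

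$$\varphi(x)=\Big(\sum_{b\in\mathcal B}\sum_{i=0}^{r}\|b\lambda^ix\|^2\Big)^{1/2},\qquad \mathcal E(\xi)=\sum_{j\ge0}\varphi(\lambda^j\xi)^2,\qquad \Omega_k=\{\xi\in\mathbb R:\mathcal E(\xi)\le k\}.$$

The function $\varphi$ is bounded, even, subadditive and Lipschitz. We call $\mathcal E$ the *energy*. For $T\subset\mathbb R$ and $L\ge1$, the set of *levels* of $T$ is

$$\operatorname{lev}_L(T)=\{i\in\mathbb N_0:\ \theta^{Li}\le|\xi-\xi'|<\theta^{L(i+1)}\text{ for some }\xi,\xi'\in T\}.$$

**Theorem 4.** *There is $C_0=C_0(\lambda,\mathcal B)$ with the following property. Let $\eta>0$ and let $L$ be a power of two. For all large $k$, the set $\Omega_k$ is a union of at most $e^{\eta k}$ Borel sets $T$, each satisfying $L\,|\operatorname{lev}_L(T)|\le C_0k$.*

It is essential that $C_0$ depends on neither $\eta$ nor $L$. We begin by expanding frequencies in base $\theta$, using the classical device of rounding by traces.

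**Lemma 5.** *There are a number field $E\supset K$, a place $w$ of $E$ with $|\theta|_w>1$, a $K$-linear map $P:E\to\mathbb R$, a finite set $\mathcal D\subset E$, a constant $c_0>0$ and a map $a:\mathbb R\to E$ with these properties.*

*(i) For all $x$, $|Pa(x)-x|\le C$ and $|a(x)|_w\le C$. If $|x|\le c_0$, then $a(x)=0$.*

*(ii) If $|x'-x|\le c_0$ and $|x''-\lambda x|\le c_0$, then $a(x')-\theta a(x'')\in\mathcal D$. This element is zero if also $\varphi(x)\le2c_0$.*

*Proof.* Define $\alpha(x)\in K$ by requiring $\operatorname{Tr}(\lambda^i\alpha(x))=\lfloor\lambda^ix+1/2\rfloor$ for $0\le i<r$. All the $\alpha(x)$ lie in a fixed lattice $\Lambda\subset K$. Inverting the Vandermonde matrix of the conjugates of $\lambda$ gives

$$|\alpha(x)-x|+\sum_{\sigma\ne\mathrm{id}}|\sigma\alpha(x)|\le C\max_{0\le i<r}\|\lambda^ix\|,$$

where $\sigma$ runs over the complex embeddings of $K$.

In the situation of (ii), let $b\in\mathcal B$. The element $\alpha(bx')-\theta\alpha(bx'')$ lies in the lattice $\Lambda+\theta\Lambda$, and all its conjugates have modulus at most $C(\varphi(x)+c_0)$. It therefore lies in a fixed finite set. If $c_0$ is small and $\varphi(x)\le2c_0$, it is zero.

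In Case I take $E=K$, $a=\alpha$ and $P=\mathrm{id}$. Since $\theta$ is not a PS number, $|\theta|_w>1$ at some place $w$ other than the given real one. The values $\alpha(x)$ are bounded at that place.

In Case II take $E=K(\tau)$, let $w$ be its given real place, and put $a(x)=\tau\alpha(x)-\alpha(\tau x)$. This is bounded because $\alpha(x)-x$ is bounded. Choose $P$ with $P\tau=1$ and $P1=0$, so that $Pa=\alpha$. ∎

Fix a finite set $S$ of places of $E$, containing $w$ and the archimedean places, such that $\theta$ is an $S$-unit and $\mathcal D$ consists of $S$-integers. Let $x=\sum_{0\le j<t}x_j\theta^j$, where each $x_j$ is a signed sum of at most $m$ elements of $\mathcal D$. The triangle inequality and the product formula give

$$|x|_v\le me^{Ct}\quad(v\in S),\qquad |x|_w\ge m^{-C}e^{-Ct}\quad\text{if }x\ne0.\tag{1}$$

In Sections 3 and 4, intervals of indices are sets of consecutive integers, and their length is their cardinality.

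## 3. A first covering of $\Omega_k$

Put $W(\xi)=\{j\ge0:\varphi(\lambda^j\xi)>c_0\}$. For $\xi\in\Omega_k$ we have $|W(\xi)|\le k/c_0^2$. The next lemma is in the spirit of the work of Corvaja and Zannier on lacunary series [CZ].

**Lemma 6.** *There is $\varepsilon_1\in(0,1)$ such that the following holds for every $N$ and all $\ell\ge\ell_0(N)$. If $j\ge\ell$ and $\theta^j\le|\xi-\xi'|<\theta^{j+1}$, then $(W(\xi)\cup W(\xi'))\cap[j-\ell,j]$ cannot be covered by at most $N$ intervals of total length at most $\varepsilon_1\ell$.*

*Proof.* Suppose that there is such a cover. Put $x=\lambda^{j-\ell}(\xi-\xi')$, so that $\theta^\ell\le|x|<\theta^{\ell+1}$. Let $d_i=a(\lambda^ix)-\theta a(\lambda^{i+1}x)$. By Lemma 5,

$$a(x)=\sum_{i\ge0}d_i\theta^i.$$

We have $d_i=0$ when $i>\ell+C$. By subadditivity of $\varphi$, also $d_i=0$ when $i+j-\ell\notin W(\xi)\cup W(\xi')$.

The nonzero digits thus lie in at most $N+1$ disjoint intervals $[u_s,u_s+\ell_s)\subset[0,\ell+C]$, with $\sum\ell_s\le\varepsilon_1\ell+C$. Let $x_s$ be the part of the sum over the $s$-th interval. Discard a maximal subfamily of the $x_s$ with sum zero. Since $|Pa(x)|\ge\theta^\ell-C>0$, some terms remain. They sum to $a(x)$ and have no vanishing subsum.

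One remaining term, say $x_1$, satisfies $|Px_1|\ge\theta^\ell/(2N+2)$. Since $|Px_1|\le C\theta^{u_1+\ell_1}$, we get $u_1\ge(1-\varepsilon_1)\ell-O_N(1)$. Applying (1) to each $\theta^{-u_s}x_s$, and using that $\theta$ is an $S$-unit, gives

$$|x_1|_w\ge|\theta|_w^\ell\, e^{-C\varepsilon_1\ell-O_N(1)},\qquad \prod_s\prod_{v\in S}|x_s|_v\le e^{C\varepsilon_1\ell+C}.$$

Also $|x_s|_v\le e^{C\ell}$ for all $v\in S$. Now (T3), with $\varepsilon=\varepsilon_1$, yields

$$|a(x)|_w\ge|\theta|_w^\ell\, e^{-C\varepsilon_1\ell-O_N(1)}.$$

Here $C$ does not depend on $N$. Choose $\varepsilon_1$ with $C\varepsilon_1<\log|\theta|_w$. For large $\ell$, the last bound contradicts $|a(x)|_w\le C$. ∎

**Lemma 7.** *Let $\eta>0$ and let $M$ be a sufficiently large power of two. For all large $k$, the set $\Omega_k$ is a union of at most $e^{\eta k}$ bounded Borel sets $T$ with $|\operatorname{lev}_M(T)|\le\eta k$.*

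*Proof.* Put $\delta=\eta/10$. Fix a large integer $q$, and take $M\ge\max(2^q,\ell_0(2^q))$.

Consider a dyadic interval $J=[u\ell,(u+1)\ell)$ with $\ell\ge M$ and $u\ge1$. Divide $\widetilde J=[(u-1)\ell,(u+1)\ell)$ into dyadic intervals of length $2^{-q}\ell$. Call $J$ *busy for $\xi$* if $W(\xi)$ meets more than $\varepsilon_12^{q-1}$ of these. Lemma 6 gives:

$$\text{if }j\in J\text{ and }\theta^j\le|\xi-\xi'|<\theta^{j+1},\text{ then }J\text{ is busy for }\xi\text{ or for }\xi'.\tag{2}$$

*There are few busy intervals.* Call a dyadic interval a *fork* if $W(\xi)$ meets both its halves. There are at most $|W(\xi)|$ forks. If $J$ is busy, then $\widetilde J$ contains at least $\varepsilon_12^{q-1}-2$ forks with length in $(2^{-q}\ell,\ell]$. Each fork is counted in this way by at most $2q$ intervals $J$. So, for $q$ large, each $\xi\in\Omega_k$ has at most

$$\frac{2q\,k/c_0^2}{\varepsilon_12^{q-1}-2}\le\delta k$$

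busy intervals.

*The set $\Omega_k$ is bounded.* Let $\xi\in\Omega_k$ and $\theta^n\le|\xi|<\theta^{n+1}$. By (2) with $\xi'=0$, every dyadic $J\ni n$ with $M\le|J|\le n$ is busy for $\xi$. Hence $n\le M2^{\delta k}$. For large $k$, all distances in $\Omega_k$ are therefore less than $\theta^{|J_0|}$, where $J_0=[0,M2^{\lceil2\delta k\rceil})$.

*The covering.* Declare the dyadic intervals $[0,\ell)\subset J_0$ with $\ell\ge M$ to be busy for every $\xi$. Then (2) holds for these too. The *pattern* of $\xi$ is the set of dyadic $J\subset J_0$ with $|J|\ge M$ such that $J$ and all its ancestors in $J_0$ are busy for $\xi$.

A pattern is a rooted subtree of the binary tree with at most $4\delta k$ vertices. There are at most $4^{4\delta k}\le e^{\eta k}$ such subtrees. Partition $\Omega_k$ by pattern.

Suppose that $\xi,\xi'$ have the same pattern and $\theta^j\le|\xi-\xi'|<\theta^{j+1}$, with $j\ge0$. Descend from $J_0$ through the dyadic intervals containing $j$. By (2) and induction, each one of length at least $M$ lies in the pattern of $\xi$ or of $\xi'$, and hence in both. In particular the one of length $M$ does. So each part has at most $4\delta k$ levels. ∎

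Lemma 7 allows branching at $\eta Mk$ scales, and we have no control over $M$ in terms of $\eta$. The next section removes this loss.

## 4. Trees have large energy

Let $F\subset\mathbb Z$ be finite and $B\ge1$. An *$(F,B)$-tree* is a map $X:\{0,1\}^F\to\mathbb R$ such that

$$B^{-1}\theta^j\le|X(u)-X(u')|\le B\theta^j$$

whenever $j$ is the largest index at which $u$ and $u'$ differ. We regard $X$ as a random variable by taking $u$ uniform.

Fixing some bits gives a tree on the remaining indices. By averaging, the values of those bits can be chosen so that the expectation of a given function of $X$ does not increase.

**Proposition 8.** *There is $\varepsilon_0=\varepsilon_0(\lambda,\mathcal B)>0$ such that the following holds for every $B$, all $M\ge M_0(B)$ and all $n\ge n_0(B,M)$. If $F\subset M\mathbb Z\cap[0,n)$ and $M|F|\ge n/2$, then every $(F,B)$-tree $X$ satisfies*

$$\sum_{j=0}^{n-1}\mathbb E\,\varphi(\lambda^jX)^2\ge\varepsilon_0n.$$

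We will form an alternating sum of many coupled copies of a block of digits of $X$. Separation at the place $w$ makes the entropy of this sum small, while the branching of the tree makes it large. Playing algebraic separation against entropy growth goes back to Hochman [Ho]. The coupling uses conditionally independent trials, as in Tao's entropic Balog–Szemerédi–Gowers lemma [Ta].

*Proof.* Put $g=\lfloor M/3\rfloor$ and $m=\lfloor\theta^{M/6}\rfloor$. By taking $M$ large, we make $Bm\theta^{-g}$ as small as needed.

**Step 1: digits.** Let $X^{(j)}$ be the value of $X$ after all bits of index less than $j-g$ are set to zero. Then $|\lambda^jX^{(j)}-\lambda^jX|\le B\theta^{-g}\le c_0$. Define

$$a_j=a(\lambda^jX^{(j)}),\qquad d_j=a_j-\theta a_{j+1}.$$

Both depend only on the bits of index at least $j-g$. By Lemma 5, $d_j\in\mathcal D$, and $d_j=0$ if $\varphi(\lambda^jX)\le c_0$. Moreover,

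$$|a_j|_w\le C,\qquad|\theta^jPa_j-X|\le C\theta^j.\tag{3}$$

Partition the local field $E_w$ into cells of diameter at most $1$, so that a ball meets a number of cells bounded in terms of its radius. For $I=[j_0,j_2)$ write $d_I=(d_j)_{j\in I}$ and

$$\pi_I=\sum_{j\in I}d_j\theta^j=\theta^{j_0}a_{j_0}-\theta^{j_2}a_{j_2},\qquad y_I=\text{the cell containing }\theta^{j_2-j_0}a_{j_2}.\tag{4}$$

Split $I$ into a lower part $J'=[j_0,j_1)$ and an upper part $J=[j_1,j_2)$. By (3), (4) and $|\theta|_w>1$, the following hold up to $C$ possibilities: $d_J$ determines $y_J$; $y_I$ determines $y_J$; and $(y_I,d_J)$ determines $y_{J'}$. Hence

$$H(y_J\mid d_J)\le C,\qquad H(y_J\mid y_I)\le C,\qquad H(y_{J'}\mid y_I,d_J)\le C.\tag{5}$$

Set $f(I)=H(d_I)+H(d_I\mid y_I)$ and

$$\Delta=\big[H(d_J)-H(d_J\mid d_{J'})\big]+\big[H(d_J\mid y_J)-H(d_J\mid y_I)\big].$$

The chain rule gives

$$f(J)+f(J')-f(I)=\Delta+H(d_{J'}\mid y_{J'})-H(d_{J'}\mid y_I,d_J).$$

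By (5), it follows that

$$-C\le\Delta\le f(J)+f(J')-f(I)+C.\tag{6}$$

**Step 2: a sum with small entropy.** Take $|J|=t$ and $|J'|=Rt$, where the integer $R$ is chosen below. Construct a Markov chain $u^1,\dots,u^{2m}$ of bit strings, with $u^1$ uniform:

- for odd $i$, choose $u^{i+1}$ uniformly among the strings with the same $y_I$ as $u^i$;
- for even $i$, choose $u^{i+1}$ uniformly among the strings with the same $d_{J'}$ as $u^i$.

Every $u^i$ is uniform. A superscript $i$ denotes evaluation at $u^i$. Let

$$Z=\sum_{i=1}^{2m}(-1)^i\pi_J^i.$$

For odd $i$, (3) and (4) give $|\pi_I^{i+1}-\pi_I^i|_w\le C|\theta|_w^{j_0}$. For even $i$, we have $\pi_{J'}^{i+1}=\pi_{J'}^i$. Since $\pi_I=\pi_J+\pi_{J'}$, summing gives

$$|Z+\pi_{J'}^{2m}-\pi_{J'}^1|_w\le Cm|\theta|_w^{j_0}.$$

By (1), distinct possible values of $Z$ are at $w$-distance at least $|\theta|_w^{j_0+Rt}(4m)^{-C}e^{-Ct}$. Choose $R$ large, depending only on $\lambda$ and $\mathcal B$. Then, for $t$ large in terms of $m$, the pair $(d_{J'}^1,d_{J'}^{2m})$ determines $Z$. Thus

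$$H(Z)\le2H(d_{J'}).\tag{7}$$

**Step 3: comparison with independent summands.** Write $\mathbf d=(d_J^i)_i$ and $\mathbf y=(y_J^i)_i$, and let $\mathbb P$ be their joint law. Define a second law $\mathbb P^*$ as follows. The vector $\mathbf y$ has the same distribution as before. Given $\mathbf y$, the $d_J^i$ are independent, and $d_J^i$ has the law of $d_J$ conditioned on $y_J=y_J^i$.

Each pair $(y_J^i,d_J^i)$ has the law of $(y_J,d_J)$, so the relative entropy is

$$D(\mathbb P\,\|\,\mathbb P^*)=2mH(d_J\mid y_J)-H(\mathbf d\mid\mathbf y).$$

By the chain rule and the Markov property,

$$H(\mathbf d)\ge\sum_iH(d_J^i\mid u^1,\dots,u^{i-1})\ge mH(d_J\mid y_I)+mH(d_J\mid d_{J'}).$$

For odd $i$, the cells $y_J^i$ and $y_J^{i+1}$ are within distance $1$, because $y_I^i=y_I^{i+1}$. With (5), this gives

$$H(\mathbf y)\le mH(y_J)+Cm\le m\big[H(d_J)-H(d_J\mid y_J)\big]+Cm.$$

Since $H(\mathbf d\mid\mathbf y)\ge H(\mathbf d)-H(\mathbf y)$, we conclude that

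$$D(\mathbb P\,\|\,\mathbb P^*)\le m\Delta+Cm.\tag{8}$$

**Step 4: anticoncentration.** Let $F_J=\{j\in F:[j-g,j+g]\subset J\}$. For $j\in F_J$ put $s_j=\theta^j/(2B)$ and

$$\zeta_j=P\pi_{[j-g,j+g]}=\theta^{j-g}Pa_{j-g}-\theta^{j+g+1}Pa_{j+g+1}.$$

Flipping bit $j$ leaves $y_J$, $a_{j+g+1}$ and all digits of index above $j+g$ unchanged. By (3), it changes $\zeta_j$ by at least $\theta^j/B-C\theta^{j-g}>s_j$. So, given $y_J$ and the digits of $J$ above $j+g$, the variable $\zeta_j$ lies in any closed interval of length $s_j$ with probability at most $1/2$.

Fix $z\in E$. The digits below $j-g$ contribute at most $Cm\theta^{j-g}\le s_j/2$ to $PZ$ in absolute value. Hence $Z=z$ implies, for every $j\in F_J$, the event

$$\mathcal A_j=\Big\{\Big|\sum_i(-1)^iP\pi^i_{[j-g,j_2)}-Pz\Big|\le s_j/2\Big\}.$$

Work under $\mathbb P^*$, and condition on $\mathbf y$ and on the digits above $j+g$ in all $2m$ copies. This determines $\mathcal A_{j'}$ for every $j'\in F_J$ with $j'>j$, because $M>2g$. The variables $\zeta_j^i$ remain independent. By (T4), the conditional probability of $\mathcal A_j$ is at most $C/\sqrt m\le e^{-M\chi/13}$. Therefore

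$$\mathbb P^*(Z=z)\le e^{-|F_J|M\chi/13}\quad\text{for every }z.$$

The data processing inequality now gives $D(\mathbb P\,\|\,\mathbb P^*)\ge|F_J|M\chi/13-H(Z)$. Combining this with (6), (7) and (8), we obtain

$$\frac{M\chi}{13}|F_J|\le2H(d_{J'})+m\big[f(J)+f(J')-f(I)\big]+Cm.\tag{9}$$

**Step 5: averaging.** Fix $B$ and $M$, and suppose that there are counterexamples for arbitrarily large $n$. Pass to a subsequence along which

$$\bar f(t)=\lim_n\frac1n\sum_{j=0}^{n-1}f([j,j+t))$$

exists for every $t$. This is possible because $0\le f(I)\le2|I|\log|\mathcal D|$. By (6), $\bar f(t+t')\le\bar f(t)+\bar f(t')+C$. By Fekete's lemma $\bar f(t)/t$ converges, and so

$$\bar f(t)+\bar f(Rt)-\bar f((R+1)t)=o(t).$$

In a counterexample, the probability that $d_j\ne0$, averaged over $0\le j<n$, is at most $\varepsilon_0/c_0^2$. By concavity of entropy, the average of $H(d_j)$ is then at most $\psi(\varepsilon_0)$. Here $\psi$ depends only on $c_0$ and $|\mathcal D|$, and $\psi(\varepsilon)\to0$ as $\varepsilon\to0$.

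Average (9) over $0\le j_0<n$ and let $n\to\infty$. Since $M|F|\ge n/2$, we get

$$\frac{\chi}{26}(t-2g)\le2Rt\,\psi(\varepsilon_0)+m\cdot o(t)+Cm.$$

Dividing by $t$ and letting $t\to\infty$ gives $\chi\le52R\,\psi(\varepsilon_0)$. This fails for small $\varepsilon_0$, chosen independently of $B$ and $M$. ∎

We now remove the assumption that $F$ has positive density, by adding rescaled copies of a sparse tree until the sum is dense.

**Proposition 9.** *There is $C_1=C_1(\lambda,\mathcal B)$ with the following property. For all $B,M\ge1$, with $M$ an integer, there is $C(B,M)$ such that every $(F,B)$-tree $X$ with $F\subset M\mathbb N_0$ satisfies*

$$M|F|\le C_1\,\mathbb E\,\mathcal E(X)+C(B,M).$$

*Proof.* We may replace $M$ by any multiple $M'$. Indeed, choose $0\le c<M'$ such that $F\cap(c+M'\mathbb Z)$ has at least $M|F|/M'$ elements. Fix the other bits without increasing the expected energy. Then multiply $X$ by $\lambda^c$. This shifts the indices into $M'\mathbb N_0$, preserves $B$, and does not increase the energy.

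So assume that $M\ge M_0(2B)$ and $B\sum_{l\ge1}\theta^{-lM}\le1/(2B)$. For $n=2^sM\ge n_0(2B,M)$, put

$$F_n=F\cap[2n,4n),\qquad \kappa_n=\sum_{n\le j<5n}\mathbb E\,\varphi(\lambda^jX)^2.$$

We claim that $M|F_n|\le5\kappa_n/\varepsilon_0$. Each $j$ lies in at most three of the intervals $[n,5n)$, so summing the claim proves the proposition with $C_1=15/\varepsilon_0$.

Assume that $F_n\neq\emptyset$, and put $N=\lceil3n/(M|F_n|)\rceil$. Since $M|F_n|\le2n$, we have $N\le5n/(M|F_n|)$.

Choose $t_1,\dots,t_N$ independently and uniformly in $M\mathbb Z\cap[n,4n)$. A given $j\in M\mathbb Z\cap[0,n)$ lies in $F_n-t_i$ with probability $M|F_n|/(3n)$. It therefore lies in at least one of these sets with probability at least $1-1/e$. So we can fix the $t_i$ such that

$$F'=[0,n)\cap\bigcup_i(F_n-t_i)\quad\text{satisfies}\quad M|F'|\ge n/2.$$

Let $X_1,\dots,X_N$ be independent copies of $X$, and put $X'=\sum_i\pm\lambda^{t_i}X_i$ with independent uniform signs. For real numbers $x_i$ we have $\mathbb E\|\sum\pm x_i\|^2\le\sum\|x_i\|^2$, as one sees by reducing each $x_i$ to $[-1/2,1/2]$. Hence

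$$\sum_{j=0}^{n-1}\mathbb E\,\varphi(\lambda^jX')^2\le N\kappa_n.\tag{10}$$

For each $j\in F'$, select one $i$ with $j+t_i\in F_n$, and give the name $j$ to bit $j+t_i$ of $X_i$. Fix the signs and all unselected bits so that (10) still holds.

The result is an $(F',2B)$-tree. To see this, let $j$ be the largest index at which two strings differ. The copy that owns $j$ changes $X'$ by an amount between $\theta^j/B$ and $B\theta^j$. The largest changed indices of the other copies are distinct multiples of $M$ below $j$. Together these copies change $X'$ by at most $B\sum_{l\ge1}\theta^{j-lM}\le\theta^j/(2B)$.

Proposition 8 now gives $N\kappa_n\ge\varepsilon_0n$, which proves the claim. ∎

## 5. Proof of Theorem 4

Apply Lemma 7 with $\eta/3$ and a power of two $M\ge L$. Let $T$ be one of the resulting sets. Put $G=\operatorname{lev}_M(T)$ and $Q=\theta^M$.

Split $T$ into at most $3^{|G|}$ parts according to the residues of $\lfloor2\xi/Q^i\rfloor$ modulo $3$, for $i\in G$. In a single part, and for each $i\in G$, every distance is either less than $Q^i/2$ or greater than $Q^i$. So $|\xi-\xi'|<Q^i$ is an equivalence relation on that part.

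*Claim.* Let $U$ be a bounded Borel set with $\operatorname{lev}_M(U)\subset G$, on which these relations are equivalence relations. Then $U$ is a union of Borel sets $U_F$, indexed by $F\subset G$, such that each nonempty $U_F$ has $\operatorname{lev}_M(U_F)\subset F$ and contains the image of an $(MF,Q)$-tree.

We use induction on $|G|$, as in the Sauer–Shelah lemma. The case $G=\emptyset$ is trivial. Otherwise let $i=\max G$, and apply the induction hypothesis with $G\setminus\{i\}$ to each class of the relation $|\xi-\xi'|<Q^i$. Points in different classes are at distance in $[Q^i,Q^{i+1})$.

For each $F\subset G\setminus\{i\}$, take the union of the sets labelled $F$ in the various classes. If just one of them is nonempty, label the union $F$. If at least two are nonempty, label it $F\cup\{i\}$. In the latter case, trees from two different classes form the two halves of the required tree. This proves the claim.

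We have now covered $\Omega_k$ by at most $e^{\eta k/3}6^{\eta k/3}\le e^{\eta k}$ nonempty sets $U_F$. Each contains an $(MF,Q)$-tree whose values have energy at most $k$. By Proposition 9, for large $k$,

$$L\,|\operatorname{lev}_L(U_F)|\le M|F|\le C_1k+C(Q,M)\le2C_1k.$$

Take $C_0=2C_1$. ∎

## 6. Absolute continuity

In this section $Q=\theta^L$ and $\hat\sigma(\xi)=\int e^{2\pi i\xi x}\,d\sigma(x)$. For a probability measure $\sigma$, define

$$\beta(\sigma)=\sup_{x\in\mathbb R}\ \sum_{n=0}^{\lfloor Q\rfloor}\ \sup_{[x+n,\,x+n+1)}|\hat\sigma|^2\ \in[1,2Q].$$

We need two estimates for this quantity.

First, if $\sigma$ is supported in an interval of length $D$, then

$$\beta(\sigma)\le C_D\,Q\,(\sigma\times\sigma)\{|x-y|\le1/Q\}.\tag{11}$$

To prove this, translate the support into $[0,D]$. The Fourier transform of $(1-Q|x|)_+$ is nonnegative, and is at least $1/(3Q)$ on $[-Q/2,Q/2]$. So, for bounded $v$, the integral of $|\widehat{v\sigma}|^2$ over any interval of length $Q$ is at most $3Q\|v\|_\infty^2(\sigma\times\sigma)\{|x-y|\le1/Q\}$. Apply this with $v=1$ and $v(x)=x$. Then use the inequality $\sup_U|\hat\sigma|^2\le\int_U(2|\hat\sigma|^2+|\hat\sigma'|^2)$ on unit intervals $U$.

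Second, let $\sigma_0,\sigma_1,\dots$ be probability measures, and let $T$ be a Borel set with $\operatorname{lev}_L(T)\subset F$, where $F$ is finite. Then

$$\int_T\prod_{i\in F}|\hat\sigma_i(Q^{-i}\xi)|^2\,d\xi\le\prod_{i\in F}\beta(\sigma_i).\tag{12}$$

If $F=\emptyset$, this holds because $T$ has diameter at most $1$. Otherwise let $i=\max F$. Cover $T$ by $\lfloor Q\rfloor+1$ consecutive half-open intervals of length $Q^i$. The part of $T$ in each has its levels in $F\setminus\{i\}$. Bound the $i$-th factor by its supremum on each interval, and use induction.

We will also truncate the digits. Given a finite set of values, let $A'=A$ when $A$ lies in this set and $A'=0$ otherwise. Put $A''=A-A'$. Since $H(A)<\infty$, we can make $H(A'')$ arbitrarily small. Subadditivity of entropy gives

$$h(A,\lambda)\le h(A',\lambda)+H(A'').\tag{13}$$

**Lemma 10.** *Suppose that $h(A,\lambda)>\chi$, and let $\varepsilon>0$. For all large $L$, there is a function $\omega$ of $(A_0,\dots,A_{L-1})$ such that the conditional law $\sigma_\omega$ of $\sum_{j<L}A_j\lambda^j$ given $\omega$ satisfies $\mathbb E\log\beta(\sigma_\omega)\le\varepsilon L$.*

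*Proof.* Truncate so that $H(A'')<\varepsilon/3$ and $h(A',\lambda)>\chi$. Put $V=\sum_{j<L}A_j'\lambda^j$ and

$$\Gamma=\{v:\ \mathbb P(|V-v|\le1/Q)\le e^{\varepsilon L/3}/Q\}.$$

The variable $V$ is within $O(1/Q)$ of $\sum_{j\ge0}A'_j\lambda^j$. So (T1) gives $\mathbb P(V\in\Gamma)\to1$ as $L\to\infty$.

Let $\omega=(A_0'',\dots,A_{L-1}'',\mathbf 1_{V\in\Gamma})$, and let $p_\omega$ be the probability of the value $\omega$. The measure $\sigma_\omega$ is a translate of the conditional law of $V$. Its support therefore has diameter bounded independently of $L$. On the event $V\in\Gamma$, (11) gives $\beta(\sigma_\omega)=O(e^{\varepsilon L/3}/p_\omega)$. Hence

$$\mathbb E\log\beta(\sigma_\omega)\le O(1)+\varepsilon L/3+H(\omega)+\mathbb P(V\notin\Gamma)\log(2Q).$$

Since $H(\omega)\le\varepsilon L/3+\log2$, this is at most $\varepsilon L$ for large $L$. ∎

**Proposition 11.** *Let $\mu$ be the law of $\sum A_j\lambda^j$, with $h(A,\lambda)>\chi$. Let $\rho$ be a probability measure with $|\hat\rho|^2\le e^{-c\mathcal E}$ for some $c>0$. Then $\mu*\rho$ has a density in $L^q$ for some $q>1$. If $A$ satisfies the hypotheses of Theorem 1(b), one can take $q=2$.*

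*Proof.* Put $\varepsilon=c/(8C_0)$, and take a power of two $L$ for which Lemma 10 holds. Since $\log\beta$ is bounded, there is $\gamma\in(0,1/2)$ with

$$\mathbb E\,\beta(\sigma_\omega)^\gamma\le e^{2\gamma\varepsilon L}.$$

Divide the digits into consecutive blocks of length $L$, and condition on the corresponding i.i.d. variables $\omega_0,\omega_1,\dots$. This writes $\mu=\mathbb E\mu_{\boldsymbol\omega}$, where

$$\hat\mu_{\boldsymbol\omega}(\xi)=\prod_{i\ge0}\hat\sigma_{\omega_i}(Q^{-i}\xi).$$

Apply Theorem 4 with this $L$ and with $\eta=\gamma c/4$. By (12), independence, and subadditivity of $x\mapsto x^\gamma$, for large $k$ we have

$$\mathbb E\Big(\int_{\Omega_k}|\hat\mu_{\boldsymbol\omega}|^2\Big)^\gamma\le e^{\eta k}\,e^{2\gamma\varepsilon C_0k}=e^{\gamma ck/2}.$$

Outside $\Omega_{k-1}$ we have $|\hat\rho|^2\le e^{-c(k-1)}$, and the sets $\Omega_k$ exhaust $\mathbb R$. So, for a large $k_0$,

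$$\mathbb E\Big(\int_{\mathbb R}|\hat\mu_{\boldsymbol\omega}\hat\rho|^2\Big)^\gamma\le e^{\gamma ck_0/2}+\sum_{k>k_0}e^{-\gamma c(k-1)}e^{\gamma ck/2}<\infty.$$

Thus $\mu_{\boldsymbol\omega}*\rho$ almost surely has a density $f_{\boldsymbol\omega}\in L^2$, and $\mathbb E\|f_{\boldsymbol\omega}\|_2^{2\gamma}<\infty$. Let $q=1/(1-\gamma)$. Since $\|f_{\boldsymbol\omega}\|_1=1$, Hölder's inequality gives $\|f_{\boldsymbol\omega}\|_q\le\|f_{\boldsymbol\omega}\|_2^{2\gamma}$. Hence $\mu*\rho$ has the density $\mathbb Ef_{\boldsymbol\omega}\in L^q$.

Under the hypotheses of Theorem 1(b), no conditioning is needed. By (T2) and (11), the law $\sigma$ of $\sum_{j<L}A_j\lambda^j$ satisfies $\beta(\sigma)\le e^{\varepsilon L}$ for large $L$. The same calculation with $\gamma=1$ gives $\hat\mu\hat\rho\in L^2$. ∎

**Proof of Theorem 1.** In part (b), $h=H(A)\ge-\log\sum p_i^2>\chi$. So $h>\chi$ in both parts, and $A$ is not constant. After an affine change, assume that $A$ takes the values $0$ and $1$ with positive probability.

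*Choice of $\mathcal B$.* If $\theta$ is not a PS number, take $\mathcal B=\{1\}$. If it is, we claim that $A$ takes some value $\tau\notin K$.

Suppose not, and consider any truncation $A'$. The sums $\sum_{j<n}A_j'\theta^{n-j}$ lie in a fixed lattice in $K$. They have size $O(\theta^n)$, and their other conjugates have size $O(n)$. They therefore take $O(n^r\theta^n)$ values, so $h(A',\lambda)\le\chi$. By (13), $h\le\chi$, a contradiction.

The value $\tau$ is algebraic by hypothesis, and we take $\mathcal B=\{1,\tau\}$.

*Splitting the series.* Let $N$ be a large prime. No ratio of distinct conjugates of $\lambda$ is then an $N$-th root of unity. So $\mathbb Q(\lambda^N)=K$, and $\mathcal B$ is admissible for $\lambda^N$.

Following [Sh1], write $\nu=\mu*\rho$. Here $\rho$ is the law of $\sum_jA_{Nj}\lambda^{Nj}$, and $\mu$ is the law of the remaining terms. The measure $\mu$ has ratio $\lambda^N$ and digit $A^*=\sum_{i=1}^{N-1}A_i\lambda^i$. For large $N$,

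$$h(A^*,\lambda^N)\ge Nh-H(A)>N\chi.$$

Since $A$ has atoms at $0$ and at each $b\in\mathcal B$, there is $c'>0$ with

$$|\mathbb Ee^{2\pi ixA}|^2\le1-4\sum_{b\in\mathcal B}\mathbb P(A=0)\mathbb P(A=b)\sin^2(\pi bx)\le\exp\Big(-c'\sum_{b\in\mathcal B}\|bx\|^2\Big).$$

Hence $|\hat\rho|^2\le e^{-c\mathcal E}$, where $\mathcal E$ is the energy for $(\lambda^N,\mathcal B)$ and $c=c'/(r+1)$. Proposition 11, applied with $\lambda^N$ and $A^*$, proves (a).

In part (b), the pair $(A^*,\lambda^N)$ has no exact overlaps. The squared probabilities of $A^*$ sum to $(\sum p_i^2)^{N-1}$, which is less than $\lambda^N$ for large $N$. The last assertion of Proposition 11 proves (b). ∎

## 7. Reactive gambling

Let $\theta>1$ be the bet multiplier, and let $0<p<1/2$. Let $R_n$ be the number of wins minus the number of losses in the first $n$ rounds. By the proof of [GPQZ, Theorem 6.1], the survival probability from fortune $x$ is

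$$\mathbb P\Big(\frac{\theta}{\theta-1}+(\theta-1)\mathcal S\le x\Big),\qquad \mathcal S=\sum_{n\ge1}\mathbf 1_{\{\text{round }n\text{ is won}\}}\,\theta^{R_{n-1}}.$$

The series converges almost surely. As in [GPQZ, Lemma 3.1], cut the walk at its first visits to $-1,-2,\dots$. This gives $\mathcal S=\sum_{j\ge0}A_j\theta^{-j}$ with i.i.d. digits $A_j\in\mathbb Z[\theta]$, where $A_0$ is the contribution of the rounds up to the first visit to $-1$.

The expected number of these rounds is $1/(1-2p)$. Wald's identity, applied to the information in their outcomes, gives

$$h\le H(A_0)\le\frac{-p\log p-(1-p)\log(1-p)}{1-2p}.\tag{14}$$

So Theorem 1 applies. **For every algebraic $\theta>1$, the survival probability is absolutely continuous in $x$ if $h>\log\theta$, and singular if $h<\log\theta$.**

**Proof of Corollary 3.** Let $\theta=3/2$, so that $0.405<\log\theta<0.406$. The right side of (14) increases with $p$ and is less than $0.373$ at $p=1/11$. This proves the singular case.

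For a lower bound on $h$, put $Z_n=\sum_{j<n}A_j\theta^{n-1-j}=\theta Z_{n-1}+A_{n-1}$. Reduction modulo $3$ on $\mathbb Z[1/2]$ sends $\theta$ to zero, so $Z_n\equiv A_{n-1}\pmod 3$. Consequently

$$H(Z_n)\ge H(A_{n-1}\bmod3)+H(Z_n\mid A_{n-1})=H(A_0\bmod3)+H(Z_{n-1}),$$

and $h\ge H(A_0\bmod3)$.

Modulo $3$, the digit $A_0$ is the number of wins made from level $0$ before the first visit to $-1$. This number equals $n$ with probability $(1-p)p^n$. So $A_0\bmod3$ has probabilities proportional to $(1,p,p^2)$. The entropy of this distribution increases with $p$, and at $p=1/8$ it equals

$$\log73-\frac{408}{73}\log2>0.416>\log\theta.$$

This proves the absolutely continuous case. ∎
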